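\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Global rigidity of geodesic balls in $S^n$]{Global scalar curvature rigidity of geodesic balls in $S^n$ up to a uniform radius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that geodesic balls in $S^n$ of radius at most $\frac{\pi}{16}$ are scalar curvature rigid among all spin manifolds with the same boundary, in every dimension $n \geq 3$. No closeness to the standard metric is assumed. The radius can be raised to $\frac{\pi}{4}$ for $n \geq 100$, and to any number below $\arccos \frac{1}{\sqrt{3}}$ for large $n$. The best radius known previously was smaller than $2^{-64n^2}$.
\end{abstract}
\maketitle

\section{Introduction}

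The positive mass theorem of Schoen and Yau \cite{Schoen-Yau} and Witten \cite{Witten} implies that a Euclidean ball is determined by its boundary metric together with lower bounds for the scalar curvature and the boundary mean curvature (see \cite{Miao}, \cite{Shi-Tam}). Min-Oo conjectured an analogous statement for the hemisphere. His conjecture was disproved in all dimensions $n \geq 3$ by Brendle, Marques, and Neves \cite{Brendle-Marques-Neves}.

Smaller balls behave differently. Let $\overline{g}$ be the standard metric on $S^n$, $n \geq 3$, and let $B_r \subset S^n$ be a closed geodesic ball of radius $r < \frac{\pi}{2}$. By a \emph{fill-in} of $\partial B_r$ we mean a smooth, compact, connected Riemannian manifold $(M^n,g)$ with the following properties:
\begin{itemize}
\item The boundary $\partial M$ is identified with $\partial B_r$ by an isometry.
\item $R_g \geq n(n-1)$ on $M$.
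\item $H_g \geq (n-1) \cot r$ on $\partial M$.
\end{itemize}
A fill-in is \emph{trivial} if the identification of the boundaries extends to an isometry from $(M,g)$ to $(B_r,\overline{g})$.

Brendle and Marques \cite{Brendle-Marques} proved that a fill-in $(B_r,g)$ is trivial if $g$ is $C^2$-close to $\overline{g}$ and $\cos r \geq \frac{2}{\sqrt{n+3}}$. Cox, Miao, and Tam \cite{Cox-Miao-Tam} enlarged the range of radii, and the local problem was recently settled:

\begin{theorem}[L.~Gong, J.~Wei \cite{Gong-Wei}]
Let $r < \frac{\pi}{2}$. If $g$ is sufficiently close to $\overline{g}$ in $C^{2,\alpha}$ and $(B_r,g)$ is a fill-in of $\partial B_r$, then it is trivial.
\end{theorem}

The closeness assumption cannot be dropped for all $r$. The examples in \cite{Brendle-Marques-Neves} are standard near the equator, so they restrict to nontrivial fill-ins when $r$ is close to $\frac{\pi}{2}$. Whether it can be dropped for small $r$ was a question recorded by Gromov \cite[Section 3.12.2]{Gromov}. It was answered as follows:

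\begin{theorem}[Y.~Zhang, B.~Zhao \cite{Zhang-Zhao}]
\label{zz}
For each $n \geq 3$ there is a number $r_*(n) > 0$ such that every oriented fill-in of $\partial B_r$ is trivial if $r \leq r_*(n)$.
\end{theorem}

According to a remark in \cite{Zhang-Zhao}, one may take $n(n-1) \sin^2 r_*(n) = 2^{-128n^2}$. Our main result gives a radius which does not shrink with the dimension.

\begin{theorem}
\label{main.theorem}
Every spin fill-in of $\partial B_r$ is trivial in each of the following cases:
\begin{itemize}
\item $n \geq 3$ and $r \leq \frac{\pi}{16}$.
\item $n \geq 4$ and $r \leq \frac{\pi}{12}$.
\item $n \geq 16$ and $r \leq \frac{\pi}{6}$.
\item $n \geq 100$ and $r \leq \frac{\pi}{4}$.
\item $\cos r > \frac{1}{\sqrt{3}}$ and $n$ is larger than a number depending only on $r$.
\end{itemize}
\end{theorem}

The spin condition is automatic for metrics on the ball, which is the setting of \cite{Brendle-Marques}. Following \cite{Gong-Wei}, let $r_{\text{\rm glob}}(n)$ be the supremum of all $a$ such that, for $r < a$, every fill-in of the form $(B_r,g)$ is trivial.

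\begin{corollary}
We have $r_{\text{\rm glob}}(n) \geq \frac{\pi}{16}$ for all $n \geq 3$, and
\[\liminf_{n \to \infty} r_{\text{\rm glob}}(n) \geq \arccos \tfrac{1}{\sqrt{3}} \approx 54.7^\circ.\]
\end{corollary}

Since $r_{\text{\rm glob}}(n) < \frac{\pi}{2}$, this determines $r_{\text{\rm glob}}(n)$ up to a factor $8$, and up to a factor $2$ for $n \geq 100$. We do not determine its exact value. Note also that Theorem \ref{zz} covers non-spin manifolds, while ours does not. For $n=3$ there is no difference, since oriented three-manifolds are spin.

The proof uses the Dirac operator and is independent of \cite{Brendle-Marques}, \cite{Gong-Wei}, and \cite{Zhang-Zhao}. On the sphere, the weight $x_{n+1}$ used in \cite{Brendle-Marques} is a difference $|\varphi|^2 - |\chi|^2$, where $\varphi$ and $\chi$ are twistor spinors and $\chi$ is the product of $\varphi$ with the stereographic coordinate. On a fill-in, we replace this coordinate by a map $y$ solving a semilinear elliptic system, and we solve a Dirac equation for $\varphi$ with potential $y$. An integral identity shows that the twistor energy of $\varphi y$ is at least that of $\varphi$. On the other hand, $|y| < 1$, and we prove that the failure of $y$ to be an isometry is controlled by the twistor energy of $\varphi$, with constants that stay bounded as $n \to \infty$. This forces the energy to vanish.

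Several ingredients come from earlier work. The twistor form of the Lichnerowicz formula goes back to Friedrich \cite{Friedrich}. The use of twisted spinors and an index argument goes back to Llarull \cite{Llarull}, and our boundary condition for $\varphi$ is of the type used in \cite{Brendle} and \cite{Bar-Brendle-Hanke-Wang}. Spinors on manifolds glued along a hypersurface were used in \cite{Shi-Tam}. The map $y$ is a variant of the harmonic coordinates in \cite{Bartnik}. Finally, the proof in \cite{Zhang-Zhao} also rests on an error estimate which is linear in a mass-like quantity, although it is obtained by different means.

\section{The Dirac operator on an enlarged manifold}

Let $(M,g)$ be a spin fill-in of $\partial B_r$. We fix numbers $\rho \in (r,\frac{\pi}{2})$ and $\theta \in (0,1)$ with $\sin r \leq \theta \sin \rho$, and we put
\[s = \sin \rho, \qquad t = \tan \tfrac{\rho}{2} < 1.\]
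Note that $\frac{1-\cos \rho}{s} = t$, $\frac{1+\cos \rho}{s} = \frac{1}{t}$, and $\frac{1+t^2}{2} = \frac{t}{s}$. Let $x$ be the stereographic coordinate on $B_\rho$, so that $B_\rho = \{|x| \leq t\}$ and $\overline{g} = 4 \, (1+|x|^2)^{-2} \, |dx|^2$. We write $\omega = \frac{x}{|x|}$.

Let $N$ be the manifold obtained by attaching the annulus $B_\rho \setminus B_r$ to $M$, using Fermi coordinates on both sides of $\partial M$. Its metric, again denoted by $g$, is Lipschitz, and is smooth up to $\partial M$ from either side. As $S^{n-1}$ is simply connected, $N$ is spin. We write $\|\cdot\|$ and $\|\cdot\|_\partial$ for the $L^2$-norms on $N$ and $\partial N$, and $\nu$ for the outward unit normal.

Let $Cl_n$ be the real Clifford algebra of $\mathbb{R}^n$, with $v^2 = -|v|^2$, and let $E_1,\dots,E_n$ be the standard basis of $\mathbb{R}^n$. Let $\mathbb{S}$ be the bundle over $N$ associated with the left action of $\text{\rm Spin}(n)$ on $Cl_n$ (see \cite{Lawson-Michelsohn}, Section II.7). It splits into an even and an odd part. Tangent vectors act on the left, $\psi \mapsto X \cdot \psi$, and vectors $v \in \mathbb{R}^n$ act on the right, $\psi \mapsto \psi v$. These actions are parallel and skew-symmetric, and they commute. The Dirac operator $D$ and the twistor operator $P$ are defined by
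\[D\psi = \sum_{j=1}^n e_j \cdot \nabla_{e_j} \psi, \qquad P_X \psi = \nabla_X \psi + \frac{1}{n} \, X \cdot D\psi.\]
Thus $P\psi$ is the orthogonal projection of $\nabla \psi$ to the kernel of Clifford contraction, and $|\nabla \psi|^2 = |P\psi|^2 + \frac{1}{n} |D\psi|^2$.

Along $\partial N$ we have the boundary Dirac operator
\[A = \sum_{a=1}^{n-1} \nu \cdot e_a \cdot \nabla_{e_a} + \frac{n-1}{2} \cot \rho.\]
It is self-adjoint, anticommutes with $\nu$, and depends only on the induced metric. The frame $\frac{1+|x|^2}{2} \frac{\partial}{\partial x^i}$ identifies sections of $\mathbb{S}$ over the annulus with $Cl_n$-valued functions, and it identifies $\nu$ with $\omega$. In this trivialization, $A$ is the same operator as for the Euclidean ball of radius $s$:
\begin{equation}
\label{A}
s \, A\psi = \sum_{a=1}^{n-1} \omega \, e_a \, \partial_a \psi + \frac{n-1}{2} \, \psi.
\end{equation}
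Here, $e_a \in \mathbb{R}^n$ is a local orthonormal frame of the unit sphere, and $\partial_a$ is the derivative on the unit sphere in the direction $e_a$. All eigenvalues of $sA$ have absolute value at least $\frac{n-1}{2}$ (cf. \cite{Friedrich}). We define
\begin{align*}
Q(\psi) &= \int_{\partial N} \Big ( \frac{n-1}{2} \cot \rho \, |\psi|^2 - \langle A\psi,\psi \rangle \Big ), \\
m(\psi) &= \frac{1}{4} \int_M (R_g - n(n-1)) \, |\psi|^2 + \frac{1}{2} \int_{\partial M} (H_g - (n-1) \cot r) \, |\psi|^2 \geq 0.
\end{align*}

\begin{proposition}
For every $\psi \in H^1(N,\mathbb{S})$, we have
\begin{align}
\|\nabla \psi\|^2 + \frac{n(n-1)}{4} \, \|\psi\|^2 + m(\psi) + Q(\psi) &= \|D\psi\|^2, \label{L1} \\
\|P\psi\|^2 + \frac{n(n-1)}{4} \, \|\psi\|^2 + m(\psi) + Q(\psi) &= \frac{n-1}{n} \, \|D\psi\|^2. \label{L2}
\end{align}
\end{proposition}

\textbf{Proof.}
We integrate the formula $D^2 = \nabla^* \nabla + \frac{1}{4} R_g$ over $M$ and over the annulus, and add the results. The two contributions of the boundary Dirac operator of $\partial M$ cancel, and the two mean curvature terms combine to give the second term in $m(\psi)$. This proves (\ref{L1}), and (\ref{L2}) follows. \\

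We will use two boundary conditions. The first one is local. Let $\mathcal{K}$ be the space of even sections $\psi \in H^{1/2}(\partial N,\mathbb{S})$ with $\omega \psi = \psi \omega$. Equivalently, $\psi$ takes values in the even part of the subalgebra generated by $e_1,\dots,e_{n-1}$. For $\psi \in \mathcal{K}$, we put
\[S(\psi) = \frac{1}{4s} \int_{\partial N} \sum_{a=1}^{n-1} |e_a \psi - \psi e_a|^2.\]

\begin{lemma}
\label{K}
If $\psi \in \mathcal{K}$, then
\[Q(\psi) = -\frac{(n-1)t}{2} \, \|\psi\|_\partial^2 + S(\psi), \qquad Q(\psi \omega) = \frac{n-1}{2t} \, \|\psi\|_\partial^2 - S(\psi).\]
\end{lemma}

\textbf{Proof.}
We may assume that $\psi$ is smooth. By (\ref{A}),
\[-\omega \, A\psi = A(\omega \psi) = A(\psi \omega) = (A\psi) \, \omega + \frac{1}{s} \sum_a \omega \, e_a \, \psi \, e_a.\]
Taking the inner product with $\omega \psi = \psi \omega$ gives
\[2s \, \langle A\psi,\psi \rangle = \sum_a \langle e_a \psi,\psi e_a \rangle = (n-1) \, |\psi|^2 - \frac{1}{2} \sum_a |e_a \psi - \psi e_a|^2.\]
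Since $\langle A(\psi \omega),\psi \omega \rangle = -\langle A\psi,\psi \rangle$, both identities follow. \\

The second boundary condition is a modification of the Atiyah-Patodi-Singer condition which forces the scalar part to vanish. Let $f$ be a function on the unit sphere with $\Delta f = -\mu f$. Then $\sum_a e_a \, \partial_a \nabla f = \mu f + \omega \nabla f$. Using (\ref{A}) and $A\omega = -\omega A$, we obtain
\begin{equation}
\label{block}
s \, Af = \frac{n-1}{2} \, f + \omega \nabla f, \qquad s \, A(\omega \nabla f) = \mu f - \frac{n-3}{2} \, \omega \nabla f.
\end{equation}
Let $U_0$ and $U_2$ be the closed subspaces of $L^2(\partial N,\mathbb{S})$ spanned by the sections $f$ and by the sections $\omega \nabla f$, respectively. By (\ref{block}), the orthogonal complement of $U_0 \oplus U_2$ is invariant under $A$. Let $U_-$ be its negative spectral subspace, and define
\[\mathcal{L} = (U_2 \oplus U_-) \cap H^{1/2}(\partial N,\mathbb{S}).\]
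Every $\zeta \in \mathcal{L}$ is orthogonal to $U_0$, so its scalar part $\langle \zeta,1 \rangle$ vanishes almost everywhere. Moreover, $\int_{\partial N} \langle A\zeta,\zeta \rangle \leq -\frac{n-3}{2s} \|\zeta\|_\partial^2$ by (\ref{block}). Hence
\begin{equation}
\label{coercive}
Q(\zeta) \geq \frac{\kappa}{s} \, \|\zeta\|_\partial^2, \qquad \kappa := \frac{(n-1) \cos \rho + n-3}{2} = \frac{n-2-t^2}{1+t^2}.
\end{equation}
We denote by $H_{\mathcal{L}}^1$ the space of $H^1$-sections with boundary values in $\mathcal{L}$, and by $H_{\mathcal{K}}^1$ the space of even $H^1$-sections with boundary values in $\mathcal{K}$.

\begin{proposition}
\label{solvability}
The operator $D: H_{\mathcal{L}}^1 \to L^2$ is an isomorphism. Moreover, for every bounded measurable map $y: N \to \mathbb{R}^n$, there is a nonzero $\varphi \in H_{\mathcal{K}}^1$ with $D\varphi = -\frac{n}{2} \, \varphi y$.
\end{proposition}

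\textbf{Proof.}
We use the following facts from \cite{Bar-Ballmann1} (see Section 8 there, and also \cite{Bar-Ballmann2}), which hold for smooth metrics. A boundary condition is called elliptic if it is obtained from the negative spectral subspace of $A$ by removing a finite-dimensional space $W_-$ of smooth sections, passing to the graph of an operator of order zero with values in the positive spectral subspace, and adding a finite-dimensional space $W_+$ of smooth sections. The operator $D$ is Fredholm under such a condition, and its index is
\[\text{\rm ind}_{\text{\rm APS}} + \dim W_+ - \dim W_-,\]
where $\text{\rm ind}_{\text{\rm APS}}$ is the index for the negative spectral subspace itself. A local condition given by an eigenbundle of a symmetric involution which anticommutes with the symbol of $A$ is elliptic.

These statements about the index carry over to our Lipschitz metric. Indeed, for the APS condition, for $\mathcal{L}$, and for $\mathcal{K}$, formula (\ref{L1}) gives $\|\psi\|_{H^1} \leq C \, (\|D\psi\| + \|\psi\|)$. For $\mathcal{K}$, this uses Lemma \ref{K} and the trace inequality. Thus $D$ is semi-Fredholm. We can approximate $g$ uniformly by smooth metrics which have bounded first derivatives and agree with $g$ outside shrinking neighborhoods of $\partial M$. By the Sobolev inequality, their Dirac operators converge to $D$ in the norm of operators from $H^1$ to $L^2$. Hence they eventually have the same index as $D$.

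The APS condition is self-adjoint, since $A$ is invertible and anticommutes with $\nu$. By (\ref{L1}), $D$ is injective under this condition, and so it is bijective. The same is then true for $D$ as an operator from even to odd sections. Thus $\text{\rm ind}_{\text{\rm APS}} = 0$ in both cases.

For $\mu > 0$, the restriction of $sA$ to the plane spanned by $f$ and $\omega \nabla f$ has one positive and one negative eigenvalue, and their sum is $1$. The vector $\omega \nabla f$ corresponds to the smaller diagonal entry in (\ref{block}). Its span is therefore a graph of slope at most $1$ over the negative eigenline. For $\mu = 0$, the function $f$ is a positive eigenvector and $\omega \nabla f = 0$. Consequently, $\mathcal{L}$ is elliptic with $W_\pm = 0$, and $D: H_{\mathcal{L}}^1 \to L^2$ has index $0$. It is injective by (\ref{L1}) and (\ref{coercive}). This proves the first assertion.

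The condition $\mathcal{K}$ is elliptic, since the involution $\psi \mapsto -\omega \psi \omega$ anticommutes with left multiplication by $\omega e_a$. The number $\dim W_+ - \dim W_-$ depends only on $A$ and $\mathcal{K}$, so we may compute it on the Euclidean ball of radius $s$, where $\text{\rm ind}_{\text{\rm APS}} = 0$ as well. There, $D$ is the operator $d+d^*$ from even to odd forms, and $\mathcal{K}$ is the absolute boundary condition. The index is the Euler characteristic of the ball. Therefore, $D$ has index $1$ as an operator from $H_{\mathcal{K}}^1$ to odd $L^2$-sections. Adding the compact operator $\varphi \mapsto \frac{n}{2} \varphi y$ does not change the index, and the second assertion follows.

\section{The comparison map}

For a map $y: N \to \mathbb{R}^n$, we write
\[\lambda = \frac{1+|y|^2}{2}.\]
The stereographic coordinate on the sphere satisfies $\Delta x = -(n-2) \, \frac{1+|x|^2}{2} \, x$. We solve this equation on $N$, subject to the constraint $|y| \leq t$.

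\begin{proposition}
\label{map}
There exist a map $y \in W^{2,p}(N,\mathbb{R}^n)$, $p > n$, and a measurable function $\eta: N \to [0,1]$ such that
\[\Delta y = -(n-2) \, \eta \, \lambda \, y, \qquad |y| \leq t, \qquad y|_{\partial N} = t\omega,\]
and $\eta = 1$ on the set $\{|y| < t\}$.
\end{proposition}

\textbf{Proof.}
Let $\eta_k: [0,\infty) \to [0,1]$ be continuous, equal to $1$ on $[0,t]$, and equal to $0$ on $[t+\frac{1}{k},\infty)$. The $W^{2,p}$-theory for the Dirichlet problem applies to Lipschitz metrics. By Schauder's fixed point theorem, there is a solution of
\[\Delta y_k = -(n-2) \, \eta_k(|y_k|) \, \frac{1+|y_k|^2}{2} \, y_k, \qquad y_k|_{\partial N} = t\omega.\]
The function $|y_k|^2$ is subharmonic on the set $\{|y_k| > t+\frac{1}{k}\}$, so this set is empty. The right hand sides are uniformly bounded. Hence, along a subsequence, $y_k \to y$ weakly in $W^{2,p}$ and strongly in $C^1$, while $\eta_k(|y_k|) \to \eta$ weakly in $L^p$. The limits have the required properties. \\

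From now on, $y$ denotes this map. Along $\partial N$ we have $\lambda = \frac{t}{s}$. The annulus was attached in order to obtain the next estimate.

\begin{proposition}
\label{normal.derivative}
Suppose that
\begin{equation}
\label{beta}
\beta \geq \frac{(n-2)(1+\theta)}{\theta^{2-n}-1} + \frac{4t^2}{1-t^2}.
\end{equation}
Then $|\partial_\nu y - \lambda \omega| \leq \beta \lambda$ along $\partial N$.
\end{proposition}

\textbf{Proof.}
Let $d \in [r,\rho]$ be the spherical distance from the center of $B_\rho$, viewed as a function on the annulus. On the annulus, $|\Delta(y-x)| \leq 2(n-2) \, \frac{t^2}{s}$. Moreover, $y-x = 0$ for $d = \rho$, and $|y-x| \leq t + \tan \frac{r}{2} \leq (1+\theta) t$ for $d = r$. Consider the function
\[w = (1+\theta) \, t \, \frac{I(d)}{I(r)} + \frac{2t^2}{s \cos \rho} \, (\cos d - \cos \rho), \qquad I(d) = \int_d^\rho (\sin \sigma)^{1-n} \, d\sigma.\]
Since $I(d)$ is harmonic and $\Delta \cos d = -n \cos d$, we have $\Delta w \leq -2n \, \frac{t^2}{s}$. The maximum principle gives $\langle y-x,v \rangle \leq w$ for every unit vector $v \in \mathbb{R}^n$. Since $\partial_\nu x = \lambda \omega$ along $\partial N$, it follows that
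\[|\partial_\nu y - \lambda \omega| \leq |\partial_\nu w| = \frac{(1+\theta) \, t \, s^{1-n}}{I(r)} + \frac{2t^2}{\cos \rho}.\]
Finally,
\[I(r) \geq \int_r^\rho (\sin \sigma)^{1-n} \cos \sigma \, d\sigma \geq \frac{s^{2-n} \, (\theta^{2-n}-1)}{n-2}\]
and $\frac{2t^2}{\cos \rho} = \frac{t}{s} \, \frac{4t^2}{1-t^2}$. This proves the assertion. \\

We next derive a Hardy inequality with weight $|dy|^2$. It requires no information about the geometry of $M$.

\begin{proposition}
\label{hardy}
Suppose that $\beta$ satisfies (\ref{beta}) and that
\begin{equation}
\label{epsilon}
\varepsilon \kappa \geq 2 \, (1+\beta).
\end{equation}
Let $u = (1+\varepsilon) \, t^2 - |y|^2$ and $\gamma = \frac{(n-2)(1+t^2)}{\varepsilon}$. Then, for all $\zeta \in H^1(N,\mathbb{S})$,
\[2 \int_N \frac{|dy|^2 \, |\zeta|^2}{u} \leq \|\nabla \zeta\|^2 + \gamma \, \|\zeta\|^2 + \frac{\kappa}{s} \, \|\zeta\|_\partial^2.\]
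\end{proposition}

\textbf{Proof.}
We have $u \geq \varepsilon t^2$, with equality along $\partial N$. By Proposition \ref{map},
\[-\frac{\Delta u}{u} = \frac{2 \, |dy|^2 - 2(n-2) \, \eta \lambda \, |y|^2}{u} \geq \frac{2 \, |dy|^2}{u} - \gamma.\]
By Proposition \ref{normal.derivative},
\[-\frac{\partial_\nu u}{u} = \frac{2 \, \langle \omega,\partial_\nu y \rangle}{\varepsilon t} \leq \frac{2 \, (1+\beta)}{\varepsilon s} \leq \frac{\kappa}{s}\]
along $\partial N$. We multiply the first inequality by $|\zeta|^2$ and integrate by parts. Since $\langle \nabla u,\nabla(|\zeta|^2/u) \rangle \leq |\nabla |\zeta||^2 \leq |\nabla \zeta|^2$, the assertion follows.

\section{Comparison of two twistor energies}

By Proposition \ref{solvability}, we can choose a nonzero section $\varphi \in H_{\mathcal{K}}^1$ with $D\varphi = -\frac{n}{2} \, \varphi y$. Thus
\begin{equation}
\label{gradient}
\nabla_X \varphi = P_X \varphi + \frac{1}{2} \, X \cdot \varphi y.
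\end{equation}
We abbreviate $S = S(\varphi)$, and we define a spinor-valued one-form $T$ by
\[T(X) = \varphi \, dy(X) - \lambda \, X \cdot \varphi.\]
On the round ball, one may take $y = x$ and $\varphi = \lambda^{-1/2}$, and then $P\varphi$, $S$, and $T$ all vanish.

\begin{proposition}
\label{comparison}
We have
\[\|P\varphi\|^2 + (1+t^2) \, S \leq \big ( \big \| |y| \, P\varphi \big \| + \|T\| \big )^2.\]
\end{proposition}

\textbf{Proof.}
Let
\[F = \frac{(n-1)t}{2} \, \|\varphi\|_\partial^2, \qquad G = \frac{n(n-1)}{4} \int_N (1-|y|^2) \, |\varphi|^2,\]
and let $\tau = \sum_j \langle T(e_j),e_j \cdot \varphi \rangle$. Applying (\ref{L2}) to $\varphi$ and using Lemma \ref{K}, we obtain
\begin{equation}
\label{first}
\|P\varphi\|^2 + m(\varphi) + S = F - G.
\end{equation}

Next, consider the one-form $X \mapsto \langle X \cdot \varphi,\varphi y \rangle$. Its value on $\nu$ is $t \, |\varphi|^2$, and its divergence is
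\begin{align*}
2 \, \langle D\varphi,\varphi y \rangle + \sum_j \langle e_j \cdot \varphi,\varphi \, dy(e_j) \rangle &= -n \, |y|^2 \, |\varphi|^2 + n \lambda \, |\varphi|^2 + \tau \\
&= \frac{n}{2} \, (1-|y|^2) \, |\varphi|^2 + \tau.
\end{align*}
The divergence theorem gives
\begin{equation}
\label{second}
(n-1) \int_N \tau = 2 \, (F-G).
\end{equation}

Finally, let $\chi = \varphi y$. From (\ref{gradient}) and $y^2 = -|y|^2$, we obtain
\[\nabla_X \chi = (P_X \varphi) \, y + T(X) + \frac{1}{2} \, X \cdot \varphi.\]
The last term lies in the kernel of the projection defining $P$. Hence
\begin{equation}
\label{Pchi}
|P\chi| \leq |y| \, |P\varphi| + |T|.
\end{equation}
Moreover, $D\chi = \sum_j e_j \cdot T(e_j) - \frac{n}{2} \, \varphi$, so that $|D\chi|^2 \geq n\tau + \frac{n^2}{4} \, |\varphi|^2$. By Lemma \ref{K}, $Q(\chi) = F - t^2 S$. Applying (\ref{L2}) to $\chi$ therefore gives
\[\|P\chi\|^2 + m(\chi) + F - t^2 S \geq (n-1) \int_N \tau + G.\]
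Using (\ref{second}) and (\ref{first}), we conclude that
\[\|P\chi\|^2 + m(\chi) - t^2 S \geq F - G = \|P\varphi\|^2 + m(\varphi) + S.\]
Since $|y| < 1$, we have $m(\chi) \leq m(\varphi)$. The assertion now follows from (\ref{Pchi}).

\section{Analysis of the error term}

In this section, we estimate $T$ in terms of $P\varphi$ and $S$. It is convenient to work with the $n$-tuple of sections
\[\alpha_i = \nabla y^i \cdot \varphi - \lambda \, \varphi E_i, \qquad 1 \leq i \leq n.\]
These belong to $H^1$, since $dy \in W^{1,p}$ with $p > n$. Expanding the squares shows that
\[|\alpha|^2 = |dy|^2 \, |\varphi|^2 - 2\lambda \sum_{i,j} dy^i(e_j) \, \langle e_j \cdot \varphi,\varphi E_i \rangle + n \lambda^2 \, |\varphi|^2 = |T|^2.\]

\begin{proposition}
\label{equation}
There is a measurable endomorphism $Z$ of $\mathbb{S}^{\oplus n}$, with operator norm at most $z := \frac{t}{2} \, (n-2+2\sqrt{n})$ at almost every point, such that
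\[D\alpha_i = (Z\alpha)_i - 2 \, P_{\nabla y^i} \varphi.\]
\end{proposition}

\textbf{Proof.}
For an $n$-tuple $\xi$, we write $\xi_y = \sum_k y^k \xi_k$. Since $\nabla \lambda = \sum_k y^k \, \nabla y^k$, we have
\begin{equation}
\label{alpha.y}
\alpha_y = \nabla \lambda \cdot \varphi - \lambda \, \varphi y.
\end{equation}
Using (\ref{gradient}) and (\ref{alpha.y}), we compute
\begin{align*}
D(\nabla y^i \cdot \varphi) &= -(\Delta y^i) \, \varphi - \nabla y^i \cdot D\varphi - 2 \, \nabla_{\nabla y^i} \varphi \\
&= -(\Delta y^i) \, \varphi + \frac{n-2}{2} \, (\alpha_i \, y + \lambda \, \varphi E_i \, y) - 2 \, P_{\nabla y^i} \varphi, \\
D(\lambda \, \varphi E_i) &= \alpha_y \, E_i - \frac{n-2}{2} \, \lambda \, \varphi \, y E_i.
\end{align*}
We subtract these identities. Since $E_i y + y E_i = -2y^i$, the equation for $y$ gives
\[D\alpha_i = \frac{n-2}{2} \, \alpha_i \, y - (n-2)(1-\eta) \, \lambda \, y^i \, \varphi - \alpha_y \, E_i - 2 \, P_{\nabla y^i} \varphi.\]
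At an interior point where $\eta < 1$, the function $|y|$ attains its maximum $t$, so $\nabla \lambda = 0$. At such a point, (\ref{alpha.y}) implies $\lambda \varphi = t^{-2} \, \alpha_y \, y$. Thus the desired equation holds with
\[(Z\xi)_i = \frac{n-2}{2} \, \Big ( \xi_i - 2 \, (1-\eta) \, \frac{y^i \, \xi_y}{t^2} \Big ) \, y - \xi_y \, E_i.\]
The expression in parentheses is obtained from $\xi$ by multiplying its component in the direction of $y$ by a number in $[-1,1]$. Hence $|Z\xi| \leq \frac{n-2}{2} \, t \, |\xi| + \sqrt{n} \, t \, |\xi|$, as claimed. \\

\begin{proposition}
\label{boundary.term}
Suppose that $\beta$ satisfies (\ref{beta}). If $\zeta_1,\dots,\zeta_n \in \mathcal{L}$, then
\[\Big ( \int_{\partial N} \sum_i \langle \nu \cdot \alpha_i,\zeta_i \rangle \Big )^2 \leq \frac{t^2 \, (8+\beta^2)}{2s} \, S \, \|\zeta\|_\partial^2.\]
\end{proposition}

\textbf{Proof.}
Along $\partial N$, let $b = \partial_\nu y - \lambda \omega$ and $E_i^\top = E_i - \omega^i \omega$. The tangential part of $\nabla y^i$ is $\lambda E_i^\top$, and $\omega \varphi = \varphi \omega$. Therefore
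\[\nu \cdot \alpha_i = -b^i \, \varphi + \lambda \, \omega \, (E_i^\top \varphi - \varphi E_i^\top).\]
Since $\zeta_i$ has no scalar part, we may replace the term $b^i \varphi$ by $b^i \varphi'$, where $\varphi' = \varphi - \langle \varphi,1 \rangle$. The two terms on the right are orthogonal, because the first lies in the subalgebra generated by $e_1,\dots,e_{n-1}$ and the second lies in $\omega$ times this subalgebra. If $\varphi_k$ denotes the component of $\varphi$ of degree $k$, then only even $k$ occur, and
\[\sum_i |E_i^\top \varphi - \varphi E_i^\top|^2 = \sum_a |e_a \varphi - \varphi e_a|^2 = \sum_k 4k \, |\varphi_k|^2 \geq 8 \, |\varphi'|^2.\]
By Proposition \ref{normal.derivative}, $|b| \leq \beta \lambda$. Thus the squared $L^2$-norm of the modified $n$-tuple is at most $\lambda^2 \, (1+\frac{\beta^2}{8}) \cdot 4sS$, where $\lambda = \frac{t}{s}$. The assertion follows from the Cauchy-Schwarz inequality. \\

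\begin{theorem}
\label{key.estimate}
Suppose that (\ref{beta}) and (\ref{epsilon}) hold, and let $\delta \in (0,1)$ satisfy
\begin{equation}
\label{delta}
t^2 \, (n-2+2\sqrt{n})^2 \leq \delta \, \Big ( n(n-1) - \frac{4(n-2)(1+t^2)}{\varepsilon} \Big ).
\end{equation}
Then
\[\sqrt{1-\delta} \; \|T\| \leq \sqrt{2} \; \| \sqrt{u} \, P\varphi \| + t \, \sqrt{\frac{(8+\beta^2) \, S}{2\kappa}}.\]
\end{theorem}

\textbf{Proof.}
Condition (\ref{delta}) says that $z^2 \leq \delta \, (\frac{n(n-1)}{4} - \gamma)$. In particular, $z^2 < \frac{n(n-1)}{4}$. By (\ref{L1}) and (\ref{coercive}), we have $\|D\zeta\|^2 \geq \frac{n(n-1)}{4} \|\zeta\|^2$ on $H_{\mathcal{L}}^1$. Using Proposition \ref{solvability} and a Neumann series, we find $\zeta_1,\dots,\zeta_n \in H_{\mathcal{L}}^1$ such that
\[D\zeta - Z^* \zeta = \alpha.\]
Let $L^2 = \|\nabla \zeta\|^2 + \gamma \, \|\zeta\|^2 + \frac{\kappa}{s} \, \|\zeta\|_\partial^2$. Again by (\ref{L1}) and (\ref{coercive}),
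\[L^2 + \frac{z^2}{\delta} \, \|\zeta\|^2 \leq \|D\zeta\|^2 \leq (\|\alpha\| + z \, \|\zeta\|)^2 \leq \frac{\|\alpha\|^2}{1-\delta} + \frac{z^2}{\delta} \, \|\zeta\|^2.\]
Hence $\sqrt{1-\delta} \, L \leq \|\alpha\|$. On the other hand, Green's formula and Proposition \ref{equation} give
\begin{align*}
\|\alpha\|^2 &= \int_N \langle D\alpha - Z\alpha,\zeta \rangle - \int_{\partial N} \sum_i \langle \nu \cdot \alpha_i,\zeta_i \rangle \\
&\leq 2 \int_N |P\varphi| \, |dy| \, |\zeta| + \Big | \int_{\partial N} \sum_i \langle \nu \cdot \alpha_i,\zeta_i \rangle \Big |.
\end{align*}
By Proposition \ref{hardy}, the first term is at most $\sqrt{2} \, \|\sqrt{u} \, P\varphi\| \, L$. By Proposition \ref{boundary.term} and the inequality $\|\zeta\|_\partial^2 \leq \frac{s}{\kappa} L^2$, the second term is at most $t \, \big ( \frac{(8+\beta^2) S}{2\kappa} \big )^{1/2} L$. Since $\|\alpha\| = \|T\|$, this proves the theorem.

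\section{Proof of Theorem \ref{main.theorem}}

We first combine the results of the previous two sections into a numerical criterion. Recall that $\kappa = \frac{n-2-t^2}{1+t^2}$.

\begin{proposition}
\label{criterion}
Suppose that $t,\theta,\delta \in (0,1)$ and $\beta,\varepsilon > 0$ satisfy (\ref{beta}), (\ref{epsilon}), (\ref{delta}), and
\begin{equation}
\label{Gamma}
\Gamma := \frac{t^2}{1-\delta} \, \Big ( (1+\varepsilon)(3-\delta) + \frac{8+\beta^2}{2 \, (n-2-t^2)} \Big ) < 1.
\end{equation}
If $\sin r \leq \frac{2\theta t}{1+t^2}$, then every spin fill-in of $\partial B_r$ is trivial.
\end{proposition}

\textbf{Proof.}
We apply the preceding results with $\rho = 2 \arctan t$. Let $a^2 = (1+\varepsilon) \, t^2 = |y|^2 + u$, and define
\[X_1 = \frac{\big \| |y| \, P\varphi \big \|}{a}, \qquad X_2 = \frac{\|\sqrt{u} \, P\varphi\|}{a}, \qquad X_3 = \sqrt{(1+t^2) \, S}.\]
Then $X_1^2 + X_2^2 = \|P\varphi\|^2$. By Proposition \ref{comparison} and Theorem \ref{key.estimate},
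\begin{align*}
X_1^2 + X_2^2 + X_3^2 &\leq \bigg ( a \, X_1 + \sqrt{\frac{2a^2}{1-\delta}} \, X_2 + \sqrt{\frac{t^2 \, (8+\beta^2)}{2\kappa \, (1+t^2)(1-\delta)}} \, X_3 \bigg )^2 \\
&\leq \Gamma \, (X_1^2 + X_2^2 + X_3^2).
\end{align*}
Since $\Gamma < 1$, we obtain $P\varphi = 0$ and $S = 0$. Theorem \ref{key.estimate} then gives $T = 0$.

By (\ref{gradient}), $\nabla_X \varphi = \frac{1}{2} X \cdot \varphi y$. Hence $\varphi$ is Lipschitz and satisfies a linear ODE along curves. As $N$ is connected and $\varphi$ is not identically zero, $\varphi$ has no zeros. The identity $T = 0$ now implies $|dy(X)| = \lambda \, |X|$ for every tangent vector $X$. In other words, $y: N \to B_\rho$ is a $C^1$-map with $y^* \overline{g} = g$.

In particular, $y$ is an open map on the interior of $N$, and so it maps the interior to the open ball. This map is a proper local diffeomorphism, hence a covering, and hence a bijection. Thus $y: N \to B_\rho$ is an isometry which restricts to the identity on the boundary. It preserves the geodesics normal to the boundary, so $y = x$ on the annulus. Consequently, $y$ restricts to an isometry from $M$ to $B_r$ which extends the given identification of the boundaries. This restriction is smooth, being an isometry of smooth Riemannian manifolds. \\

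It remains to choose the parameters. If the hypotheses of Proposition \ref{criterion} hold in some dimension $n \geq 3$, then they hold with the same parameters in all higher dimensions. Indeed, $\kappa$ is increasing in $n$, while the quantities
\[\frac{n-2}{\theta^{2-n}-1}, \qquad \frac{(n-2+2\sqrt{n})^2}{n(n-1)}, \qquad \frac{n-2}{n(n-1)}\]
are nonincreasing functions of the integer $n \geq 3$. For the second one, note that its derivative has the sign of $-2n^{3/2}+3n-2$.

Each row of the following table satisfies (\ref{beta}), (\ref{epsilon}), (\ref{delta}), and (\ref{Gamma}), as one checks by substitution:
\[\begin{array}{c|ccccc|c|l}
n & t^2 & \theta & \beta & \varepsilon & \delta & \Gamma & 2\theta t/(1+t^2) \\ \hline
3 & 0.0225 & 2/3 & 3.43 & 9.3 & 0.081 & < 0.99 & > 0.1955 > \sin \frac{\pi}{16} \\[2pt]
4 & 0.038 & 0.7 & 3.43 & 4.7 & 0.134 & < 0.94 & > 0.262 > \sin \frac{\pi}{12} \\[2pt]
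16 & 0.11 & 0.85 & 3.47 & 0.75 & 0.34 & < 0.90 & > 0.507 > \sin \frac{\pi}{6} \\[2pt]
100 & 0.1931 & 0.96 & 4.54 & 0.21 & 0.351 & < 0.998 & > 0.70715 > \sin \frac{\pi}{4}
\end{array}\]
This proves the first four cases of Theorem \ref{main.theorem}.

Finally, suppose that $\cos r > \frac{1}{\sqrt{3}}$. We choose $\rho > r$ with $\cos \rho > \frac{1}{\sqrt{3}}$, and we put $\theta = \frac{\sin r}{\sin \rho}$. Then $t^2 < 2-\sqrt{3}$, which implies $t^2 \, (3-t^2) < 1-t^2$. Hence we can find $\varepsilon > 0$ and $\delta \in (t^2,1)$ such that
\[\frac{t^2 \, (1+\varepsilon)(3-\delta)}{1-\delta} < 1.\]
Let $\beta = 1 + \frac{4t^2}{1-t^2}$. With these parameters fixed, conditions (\ref{beta}), (\ref{epsilon}), (\ref{delta}), and (\ref{Gamma}) hold for all sufficiently large $n$. The last case of Theorem \ref{main.theorem} therefore follows from Proposition \ref{criterion}, and the proof is complete.

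\end{document}
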